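# A fractal Weyl law for hyperbolic surfaces with a weak potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided bounds on the number of resonances of $\Delta+V$ in a strip, for every convex co-compact hyperbolic surface whose limit set has dimension $\delta\in(0,1)$. The potential is real, of class $C^r$, independent of the energy, and supported in a small disk in a funnel. For almost every such potential, and every strip of width between $r/2+10$ and $r-4$, the number of resonances up to wave number $T$ lies between $cT^{1+\delta}/\log T$ and $CT^{1+\delta}$ for all large $T$. This is the exponent conjectured by Lu, Sridhar and Zworski. In strips wider than $r+18$ the exponent is almost surely larger.

&nbsp;

By Weyl's law, a closed surface has about $\mathrm{Area}\cdot T^2/4\pi$ levels with wave number below $T$. In an open system the levels are replaced by complex resonances. Lu, Sridhar and Zworski [1] conjectured that, for a chaotic system, their number in a strip below the real axis grows like $T^{1+d_H}$, where $d_H$ is the partial dimension of the classical repeller. They tested this exponent numerically for three disks. Upper bounds of this order have since been proved in many settings. In this letter we obtain a lower bound with the same exponent, for any chaotic convex co-compact surface, after adding an arbitrarily small potential.

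Let $X=\Gamma\backslash\mathbb H$ be a non-elementary convex co-compact hyperbolic surface of infinite area, with Laplacian $\Delta\ge0$. Its limit set $\Lambda$ has dimension $\delta\in(0,1)$ and its repeller has dimension $2\delta+2$, so $d_H=\delta$. For a real, bounded, compactly supported $V$, the resolvent $R_V(k)=(\Delta+V-\frac14-k^2)^{-1}$ continues meromorphically from the upper half-plane [2]. The resonances are its poles, counted with the rank of the residue. Put
$$N_V(A,T)=\#\{k\text{ resonance}:\ \operatorname{Im}k>-A,\ 0<\operatorname{Re}k\le T\}.$$
The potential is a lower order term and does not change the classical flow.

Fix a closed embedded geodesic disk $B\subset X$ and an integer $r\ge1$. Let $C^r_B$ be the space of real $C^r$ functions vanishing outside $B$. Set $\epsilon=1/(100r)$ and $\mu_j=2^{j(1+4\epsilon)}$. Choose a maximal $\mu_j^{-1}$-separated set $\{x_{j,l}\}_l$ among the points of $B$ at distance at least $\mu_j^{-1}$ from $\partial B$. With $0\le\psi_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$, define
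$$W_\omega=\sum_{j\ge1}\sum_l\omega_{j,l}W_{j,l},\qquad W_{j,l}=j^{-2}\mu_j^{-r}\,\psi_0\big(\mu_j\,d(\cdot,x_{j,l})\big),$$
where the $\omega_{j,l}$ are independent and uniform on $[-1,1]$. The series converges in $C^r_B$, uniformly in $\omega$.

**Theorem.** *(a) Let $V_0\in C^r_B$. For almost every $\omega$, the potential $V=V_0+W_\omega$ satisfies*
$$N_V(A,T)\ge c\,T^{1+\delta}/\log T\qquad\text{for }A\ge r/2+10\text{ and all large }T,\tag{1}$$
$$\liminf_{T\to\infty}\frac{\log N_V(A,T)}{\log T}\ge2-(1-\delta)\frac{r+17}{A-1}>1+\delta\qquad\text{for }A>r+18.\tag{2}$$
*(b) Suppose that the center of $B$ lies outside the convex core, and that the radius is small enough, depending on $X$ and the center. Then every $V\in C^r_B$ satisfies*
$$N_V(A,T+1)-N_V(A,T)\le CT^\delta\qquad\text{for }1\le A\le r-4,\ T\ge1.\tag{3}$$

For such a disk and $r\ge28$, we therefore have almost surely
$$\lim_{T\to\infty}\frac{\log N_V(A,T)}{\log T}=1+\delta,\qquad \frac r2+10\le A\le r-4,\tag{4}$$
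which is the form of the law tested in [1]. Since $V_0$ is arbitrary, (4) is prevalent in $C^r_B$ in the sense of [3]. It holds for a dense set of potentials, because $W_\omega$ is arbitrarily small with positive probability. By (2), the range of $A$ in (3) is optimal up to an additive constant.

Fractal upper bounds originate with Sjöstrand [4]. For $V=0$, (3) is due to Guillopé, Lin and Zworski [5]. Smooth systems and convex obstacles are treated in [6], and smaller exponents in narrow strips in [7,8].

The published lower bounds in strips for fractal repellers are, to our knowledge, sublinear. Guillopé and Zworski [9] obtained $T^{1-\varepsilon}$ along a sequence, and similar bounds hold in other geometries [10]. Jakobson and Naud [11] found bounds depending on $\delta$ in logarithmic regions. The fractal law itself was proved for a Walsh-quantized map [12]. Generic lower bounds on manifolds hyperbolic near infinity [13] count resonances in large disks.

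The use of small random perturbations to force a Weyl law is due to Hager, Sjöstrand and Bordeaux Montrieux [14]. Sjöstrand also exploited the symmetry of the resolvent kernel to treat multiplicative perturbations. The exponents in those works come from phase space volume.

The following picture is heuristic and is not used in the proof. A $C^r$ potential reflects a wave with amplitude about $T^{-r}$. Without trapping, such reflections produce resonances at logarithmic depth [15]. A wave which spends time $n$ near the repeller between two reflections, however, decays at the rate $r\log T/n$. About $T^2e^{-(1-\delta)n}$ states stay for time $n$. At the Ehrenfest time $n=\log T$ this number reaches $T^{1+\delta}$, and it should then stop decreasing [16]. We prove that it does stop, up to a logarithm, until nearly twice the Ehrenfest time. This accounts for the interval of widths in (4).

The proof has four parts. We construct a determinant which detects the resonances, and use it to prove (3). We then show that the randomly perturbed resolvent is polynomially bounded at most points of the strip. This implies that the wave propagator at time $n$ is close to an operator of rank at most $N_V$. Finally we bound that rank from below by computing two moments.

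Constants $C,c$ are independent of the large parameter $T$. We write $\|\cdot\|_p$ for Schatten norms, $\sigma_i$ for singular values, and $\langle x\rangle=1+|x|$. We identify $B$ with a lift to $\mathbb H$ with center $o$, and put $\ell_\gamma=d(o,\gamma o)$. The following facts are standard [2,17]. The group $\Gamma$ is a Schottky group, and every $\gamma\ne1$ moves every point by at least some $\ell_0>0$. The orbit $\Gamma o$ and the convex hull of $\Lambda$ lie within bounded distance of each other. The set $\Lambda$ is covered by $O(h^{-\delta})$ intervals of length $h$, and
$$\#\{\gamma:\ell_\gamma\le R\}\asymp e^{\delta R}.\tag{5}$$

We also need Landau's lemma, a consequence of the Jensen and Borel–Carathéodory inequalities. Suppose $f$ is holomorphic in a disk, $\log|f|\le U$ there, and $\log|f|\ge-U$ at some point of a smaller concentric disk. Then in the smaller disk
$$f(z)=e^{\varphi(z)}\prod_{i\le I}(z-z_i),\qquad I+|\operatorname{Re}\varphi|+|\varphi''|\le CU,\tag{6}$$
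with the $z_i$ in the larger disk and $C$ depending only on the radii.

With $s=\frac12-ik$, the Green function of $\mathbb H$ at distance $d$ is
$$g(d)=c(s)e^{-sd}b(s,d),\qquad b(s,d)=\sum_{i\ge0}\frac{(s)_i(\frac12)_i}{(s+\frac12)_i\,i!}e^{-2id}.\tag{7}$$
In the region $|\operatorname{Re}s|\le|\operatorname{Im}s|$, $|\operatorname{Im}s|\ge1$, the factor $c(s)$ is holomorphic and asymptotic to $(4\pi s)^{-1/2}$, and $(s)_i/(s+\frac12)_i$ is uniformly bounded. Hence $|b|\le C(1-e^{-2d})^{-1/2}$. For $d$ bounded below, Cauchy's inequalities show that $b$ is a symbol of order zero in $s$ with bounded derivatives in $d$. In the disk model with $o=0$,
$$\phi_q(z):=d(z,q)-d(o,q)=\log\frac{(|1-\bar zq|+|z-q|)^2}{(1-|z|^2)(1+|q|)^2}.\tag{8}$$
This function is smooth in $(z,q)$ for $q\neq0,z$, up to and including $|q|=1$.

**We begin with the determinant.** Fix $A\ge1$ and let $k\in[T/4,8T]+i[-A,A+3]$. Choose a slightly larger closed embedded disk $B^+$ and a radial cutoff $\chi$, supported in its interior and equal to $1$ near $B$. Put $G_V=\chi R_V\chi$, and let $Q$ have kernel $\chi g\chi$. We regard these as operators on $L^2(\mathbb H)$. By (7), $\|Q\|_2\le CT^{-1/2}$. We have $G_0=Q+G_\Gamma$, where for $\operatorname{Re}s>1$
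$$G_\Gamma(z',z)=\chi(z')\chi(z)\sum_{\gamma\ne1}g(d(z,\gamma z')).\tag{9}$$

To continue (9) we use the transfer operator on a small neighborhood of $\Lambda$, as in [5]. Work in the half-plane model with bounded Schottky disks. Each generator $\alpha$, inverses included, maps the exterior of $\mathsf D_{\alpha^{-1}}$ onto $\mathsf D_\alpha$. Let $h=1/T$, and let $\Omega_h$ be the $h$-neighborhood of $\Lambda$ in the Poincaré metrics of these disks. Let $\mathcal H$ be the space of holomorphic functions in $L^2(\Omega_h,h^{-2}d\mathrm{Area})$. The total measure is $O(T^\delta)$. Define
$$Lf(\zeta)=\sum_{\alpha:\ \zeta\notin\mathsf D_{\alpha^{-1}}}\alpha'(\zeta)^sf(\alpha\zeta).$$
The weights are bounded, since $\operatorname{Im}\zeta=O(h)$.

By the Schwarz lemma the branches map $\Omega_h$ into $\Omega_{\theta h}$ for a fixed $\theta<1$. Factor $L$ through restriction to $\Omega_{\theta'h}$, where $\theta<\theta'<1$. In both factors the value of the output at a point is a uniformly bounded functional of the input. So both have squared Hilbert–Schmidt norm $O(T^\delta)$. When $\operatorname{Re}s=2$, a change of variables bounds the term of $\sum_iL^i$ belonging to a word $\gamma$ by $C\sup|\gamma'|$, and these bounds are summable because $\delta<1$. Thus
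$$\|L\|_1\le CT^\delta,\qquad \|(1-L)^{-1}\|\le C\ \text{ if }\operatorname{Im}k=\tfrac32.\tag{10}$$

We pass from boundary functions to solutions by the transverse Poisson transform [18],
$$\mathcal Pf(x+iy)=y^s\sum_{i\ge0}\frac{(-y^2/4)^i}{i!\,(s+\frac12)_i}f^{(2i)}(x).$$
Comparing powers of $y$ shows that this is the unique solution of $\Delta u=s(1-s)u$ for which $y^{-s}u$ is analytic in $(x,y^2)$ with boundary value $f$. For large $T$ we have $|(s+\frac12)_i|\ge2^{-i}i!$. So the series is holomorphic in $(x,y)$ and bounded by $2\sup|f|$, as long as $f$ is holomorphic in the disk of radius $2|y|$ about $x$. By (7), the function $z'\mapsto g(d(z,\gamma z'))$ is a solution of this type, with boundary value $(\gamma')^s\,p_z\circ\gamma$, where
$$p_z(\zeta)=c(s)\left(\frac{\operatorname{Im}z}{(\zeta-z)(\zeta-\bar z)}\right)^s.$$

Fix a large $C_1$. Call a reduced word long if it has a suffix $\gamma_2$ with $\ell_{\gamma_2}\ge\log T+C_1$. Write it as $\gamma_1\gamma_2$ with the shortest such suffix. Then $\ell_{\gamma_2}=\log T+O(1)$, so only $O(T^\delta)$ suffixes occur. For $z'\in B^+$ the point $\gamma_2z'=x+iy$ has $y\asymp h$ and is within $O(y)$ of $\Lambda$. If $C_1$ is large, the disk of radius $10y$ about $x$ lies in $\Omega_{h/2}$, inside the Schottky disk of the first letter of $\gamma_2$. Summing over $\gamma_1$ in (9) now gives
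$$G_\Gamma=G_{\rm sh}+E(1-L)^{-1}F,\qquad Ef=\chi\sum_{\gamma_2}(\mathcal Pf)\circ\gamma_2,\qquad Fv=\int p_z\,\chi(z)v(z)\,dz.\tag{11}$$
Here $G_{\rm sh}$ is the sum in (9) over the $O(T^\delta)$ words that are not long. The identity holds first for $\operatorname{Re}s\ge2$, and then by meromorphic continuation.

Call a function $\chi e^{ik\phi_q}a$ a *wave* if $a$ is bounded in $C^\infty(B^+)$ uniformly in $T$, and $q$ is either a point of some $\gamma B^+$ with $\gamma\ne1$ or a boundary point at distance $o(1)$ from $\Lambda$. Note that $\operatorname{Im}\gamma_2z'$ is a constant multiple of $e^{-\phi_q(z')}$ with $q=\gamma_2^{-1}\infty$, and that all derivatives of $\gamma_2$ on $B^+$ are $O(h)$. We obtain two properties.

- For inputs of norm one, the outputs of $E$, of $G_{\rm sh}$ and of its transpose are superpositions of waves with total weight $O(T^{A+1/2})$.
- For $\zeta\in\Omega_h$, the function $z\mapsto T^{1/2}\chi(z)p_z(\zeta)$ is a wave. In particular $\|F\|\le C$.

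The outputs of $E$ and $G_{\rm sh}$ also have the form $\chi u$ with $\Delta u=s(1-s)u$ on $B^+$. Expand $u$ in angular Fourier modes about $o$. Each mode lies in a one-dimensional space, and each angular derivative costs only a factor $T$. Consequently
$$E,\ G_{\rm sh}\ =\ \big(\text{rank }O(T^{1+\epsilon/2})\big)+\big(\text{trace norm }O(T^{-\infty})\big).\tag{12}$$

Now let $V$ be bounded and supported in $B$, with complex values allowed. Put
$$\mathcal T=(1+VQ)^{-1}V,\qquad Q_V=Q(1+VQ)^{-1},\qquad G_V=G_0(1+VG_0)^{-1}.$$
Let $J$ be an invertible operator on $L^2(\mathbb H)$, independent of $k$. We take $J=1$ except in the proof of (3). On $\mathcal H\oplus L^2$ define
$$\mathbf E=(E,\ G_{\rm sh}J^{-1}),\qquad \mathbf F=\binom FJ,\qquad M=(L\oplus0)-\mathbf F\mathcal T\mathbf E.$$
From (11) and $1+VG_0=(1+VQ)(1+\mathcal TG_\Gamma)$ we get
$$D(k,V):=\det(1-M)=\det(1-L)\det(1+\mathcal TG_\Gamma),\tag{13}$$
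$$S:=G_V-Q_V=(1+QV)^{-1}\mathbf E(1-M)^{-1}\mathbf F(1+VQ)^{-1}.\tag{14}$$
The function $D$ is holomorphic in $k$ and $V$.

Set $U_0=T^{1+\epsilon}$. For large $T$, uniformly for bounded $\|V\|_\infty$,
$$\log|D|\le\log\det(1+|M|)\le U_0,\qquad \log|D|\ge-U_0\ \text{ if }\operatorname{Im}k=\tfrac32.\tag{15}$$
The upper bound follows from (10) and (12). For the lower bound use (10) and (13), noting that on this line $\|G_\Gamma\|\le CT^{-1/2}$ by (9), and so $\|G_\Gamma\|_1\le T$ by (12). Since $A$ is arbitrary, (15) also holds with $A+1$ in its place. We may therefore apply (6) to $D$ in the disks
$$|k-\tau-\tfrac32i|\le A+2\qquad\text{and}\qquad|k-\tau-\tfrac32i|\le A+\tfrac52,\tag{16}$$
for $T/3\le\tau\le4T$. The smaller one contains $[\tau-1,\tau+1]+i[-A,1]$.

Two remarks on multiplicities are needed for real $V$. Expand $R_V$ in powers of $k^2-k_0^2$ at a resonance $k_0$. The resolvent equation shows that the polar coefficients are obtained from the residue by applying powers of $\Delta+V-\frac14-k_0^2$ on either side. Hence their ranges lie in the range of the residue, and that operator is nilpotent there.

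Second, by unique continuation no nonzero element of this range vanishes on $B$. The residue has a symmetric kernel, so the cutoffs $\chi$ do not lower its rank. By the Gohberg–Sigal factorization [19, App. C], $(1-M)^{-1}$ equals $P_0+\sum_{i\ge1}(k-k_0)^{-m_i}P_i$ up to invertible holomorphic factors. Here $P_i$ has rank one for $i\ge1$, and $\sum m_i$ is the order of vanishing of $D$. So (14) shows that the multiplicity of $k_0$ is at most that order.

**We can now prove (3).** Let $\rho$ be the distance to the convex hull of $\Lambda$. The convex set $\{\rho\le\rho(o)\}$ contains $\Gamma o$, and near $o$ its boundary is a strictly convex equidistant curve. The other orbit points are at distance at least $\ell_0$ from $o$. Hence the directions from $o$ to them, and to $\Lambda$, make an angle at least $\pi/2+c$ with $\nabla\rho(o)$.

Choose new half-plane coordinates with $o=i$ and $\partial_x=\nabla\rho$ at $o$. If $B^+$ is small, every wave has $\partial_x\phi_q\ge c_0>0$ on $B^+$. Let $\Pi_\pm$ be the spectral projections onto $\pm(-i\partial_x)\ge c_0T/8$. They are transposes of each other. Integration by parts in $x$ shows that $1-\Pi_+$ sends every wave to $O(T^{-\infty})$. Therefore
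$$(1-\Pi_+)E,\quad(1-\Pi_+)G_{\rm sh},\quad G_{\rm sh}(1-\Pi_-),\quad F(1-\Pi_-)\quad\text{are }O(T^{-\infty}).\tag{17}$$

Let $\mathcal T_y$ be the conjugate of $\mathcal T$ by the isometry $x\mapsto x+y$. Conjugation only translates $V$ and $\chi$, so $y\mapsto\mathcal T_y$ has $r$ derivatives bounded uniformly in $T$. Take a Schwartz function $\varphi$ whose Fourier transform equals $1$ near $0$ and is supported in $(-c_0/4,c_0/4)$. Put $\overline{\mathcal T}=\int T\varphi(Ty)\mathcal T_y\,dy$. Then $\Pi_-\overline{\mathcal T}\Pi_+=0$, and Taylor's formula gives $\mathcal T-\overline{\mathcal T}=O(T^{-r})$. Hence
$$\|\Pi_-\mathcal T\Pi_+\|\le CT^{-r}.\tag{18}$$

Take $J=\Pi_-+T^{-r}(1-\Pi_-)$, which by (13) does not change $D$. On the larger disk in (16), (17) gives
$$\|\mathbf E\|\le CT^{A+3/2},\qquad(1-\Pi_+)\mathbf E=O(T^{-\infty}),\qquad\mathbf F(1-\Pi_-)=O(T^{-r}).$$
With (18) this yields $\|\mathbf F\mathcal T\mathbf E\|\le CT^{A+3/2-r}$. For $A\le r-4$, (12) then gives $\|\mathbf F\mathcal T\mathbf E\|_1=O(T^{-1})$. So $M$ satisfies both bounds in (10), and (15) holds with $CT^\delta$ in place of $U_0$. By (6), $D$ has $O(T^\delta)$ zeros in the smaller disk. This proves part (b).

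**We turn to the resolvent bound.** From now on $B$ is arbitrary, $V=V_0+W_\omega$, $A\ge2$ and $T=2^j$. Write $W_l=W_{j,l}$ and $\partial_l=\partial/\partial\omega_{j,l}$, and set
$$U=T^{1+2\epsilon},\qquad\nu=T^{1+3\epsilon},\qquad\mu=\mu_j=T^{1+4\epsilon}.$$
Let $B'$ be the disk concentric with $B$ of half the radius, and define
$$\beta(k)=\log_+\Big(T^{-r-14}\sup_{B'\times B'}|S(k;z,z')|\Big).$$
We claim that almost surely, for all large $j$,
$$\iint_{[T/3,\,4T]+i[-A,\,-A+1]}\beta\ \le\ \tfrac12T^{-2}.\tag{19}$$

The kernel of $S$ solves $(\Delta+V-\frac14-k^2)S=0$ near $B$ in each variable. Interior elliptic estimates give $\sup_{B\times B}|S|\le CT^2\|S\|$. Using (14), (15) and the inequality $\|(1-M)^{-1}\|\le\det(1+|M|)/|D|$ [20], we obtain
$$\log\sup_{B\times B}|S|\le2U_0-\log|D|.\tag{20}$$
By (6) and Hölder's inequality, $|D|^{-c/U_0}$ has bounded integral over each unit square when $c$ is small. Since $U/U_0=T^\epsilon$, the set where $\log|D|<-U$ contributes $O(T^{-\infty})$ to (19), for every $\omega$.

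Fix $k$, and consider a line through the cube of coefficients in the direction $W_l$ or $W_l+W_{l'}$. Suppose it contains a point of the cube where $\log|D|\ge-U$. Then (6) applies to the restriction of $D$ to the complexified line. Outside the $T^{-10}$-neighborhoods of $O(U)$ zeros, the second derivative of $\log D$ along the line is $O(UT^{20})$. There are $O(\mu^4)$ directions. By Fubini's theorem and polarization, outside an event of probability $O(\mu^4UT^{-10})$,
$$\log|D|\ge-U\quad\Longrightarrow\quad|\partial_l\partial_{l'}\log D|\le T^{22}\ \text{ for all }l,l'.\tag{21}$$

We show that the two inequalities in (21) together force $\beta(k)=0$. Differentiating (13) gives $\partial_l\log D=\operatorname{tr}W_l(G_V-Q_V)$. The kernels of $G_V$ and $Q_V$ are symmetric, so a second differentiation gives
$$\partial_l\partial_{l'}\log D=-\iint W_l(z)W_{l'}(z')\,\big(S^2+2SQ_V\big)(z,z')\,dz\,dz',\tag{22}$$
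where the kernels are multiplied pointwise.

Let $(z_0,z_0')$ maximize
$$|S(z,z')|\,e^{-\nu d(z,B')-\nu d(z',B')}$$
over $B\times B$, and put $S_0=S(z_0,z_0')$. Then $\sup_{B'\times B'}|S|\le|S_0|$. We may assume that the maximum exceeds $1$. By (20), both points then lie within $2U/\nu=o(1)$ of $B'$, hence well inside $B$.

On the product of the disks of radius $1/\nu$ about these points we have $|S|\le e^2|S_0|$. Since $\nu\ge T$, the interior gradient estimate gives $|\nabla S|\le C\nu|S_0|$ on disks of half that radius. Choose $W_l$ and $W_{l'}$ supported within $2/\mu$ of $z_0$ and $z_0'$. On their supports $S=S_0(1+O(\nu/\mu))$. Estimating the term with $Q_V$ by its Hilbert–Schmidt norm, we deduce from (21) and (22) that
$$T^{22}\ge\big(\tfrac12|S_0|^2-C\mu^2|S_0|\big)\int W_l\int W_{l'}.$$
As $\int W_l\asymp j^{-2}\mu^{-r-2}$, this gives $|S_0|\le T^{r+14}$ for large $j$. Thus $\beta(k)=0$.

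On the exceptional event, $\log|D|\ge-U$ still implies $\beta\le2U$. So the expectation of the integral in (19) is $O(T\mu^4U^2T^{-10})=O(T^{-5/2})$. Markov's inequality and the Borel–Cantelli lemma prove (19).

**Next we relate resonances to singular values.** Propagation for logarithmic times was used to bound the continued resolvent from below in [21]. We use it to bound the number of poles. Suppose that
$$t:=\frac{r+17}{A-1}<2.$$
Fix $\eta>0$ smaller than $\ell_0/10$ and than the radius of $B'$. By (5) and the pigeonhole principle we can choose $n\in[t\log T,\,t\log T+C]$ with
$$\#\{\gamma:|\ell_\gamma-n|\le\eta/4\}\ge ce^{\delta n}.\tag{23}$$
Take a real $\chi_0\in C_c^\infty(B(o,\eta))$ equal to $1$ on $B(o,\eta/2)$, and a nonzero $0\le\psi\in C_c^\infty(1,2)$. As in [22] we use the entire window
$$w(k)=\int\psi(x/T)\,e^{-(k-x)^2}dx.$$
It is bounded in our strip, and is $O(e^{-T^2/5})$ there when $\operatorname{Re}k\notin(T/2,3T)$.

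Fix $\omega$ and $j$ satisfying (19). Choose $A'\in(A-1,A)$ such that the segment $[T/3,4T]-iA'$ contains no zero of $D$ and the integral of $\beta$ along it is at most $T^{-2}$. Choose $\tau_1\in[T/2-1,T/2]$ and $\tau_2\in[3T,3T+1]$ at distance at least $c/U_0$ from the real parts of the zeros in (6). By (20), $\|G_V\|\le e^{T^{3/2}}$ on the segments $\tau_i+i[-A',1]$. With $\kappa=1/\log T$, define
$$H_V=\int_{\tau_1+i\kappa}^{\tau_2+i\kappa}w(k)e^{-ikn}\chi_0R_V(k)\chi_0\,dk,$$
and define $H_0$ by the same integral with $R_0$.

On this contour $|we^{-ikn}|\le C$. The spectral theorem gives $\|R_V\|\le C/(\kappa T)$ and $\int\|R_Vf\|^2|dk|\le C\|f\|^2/(\kappa T^2)$. The same bounds hold for $R_0$ and for the adjoints. From $R_V-R_0=-R_VVR_0$ and the Cauchy–Schwarz inequality we get the first of the bounds
$$\|H_V-H_0\|\le CT^{-2}\log T,\qquad\|H_0\|\le CT^{-1}\log T.\tag{24}$$
The second follows from $\int|\lambda-k^2|^{-1}|dk|\le CT^{-1}\log T$ for real $\lambda$.

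To remove the places where the resolvent is large, put
$$\Phi(k)=\frac1{\pi i}\int_{T/3}^{4T}\frac{\beta(x-iA')}{x-iA'-k}\,dx.$$
This function is holomorphic for $\operatorname{Im}k>-A'$ and has $\operatorname{Re}\Phi\ge0$. Since $\beta$ is Lipschitz on the segment, $\Phi$ extends continuously to the interior of the segment, with real part $\beta$ there. On $\operatorname{Im}k=\kappa$ we have $\Phi=O(T^{-2})$. Inserting $e^{-\Phi}$ into the integral therefore changes $H_V$ by $O(T^{-2}\log T)$.

Now push the contour down to $\operatorname{Im}k=-A'$. The vertical sides are negligible. The bottom side contributes $O(T^{r+15}e^{-A'n})=O(T^{-2})$, by the choice of $t$. By the first remark on multiplicities, the residues add up to an operator of rank at most $N_*:=N_V(A,4T)$. With (24) we conclude that
$$\sigma_i(H_0)\le CT^{-2}\log T\qquad\text{for }i>N_*.\tag{25}$$

**It remains to show that $H_0$ has many singular values above this level.** The potential plays no further role. Let $\mathcal G=\{\gamma:|\ell_\gamma-n|\le3\eta\}$. Then $H_0=H+O(T^{-2})$ in norm, where
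$$H=e^{-n/2}T^{1/2}\sum_{\gamma\in\mathcal G}K_\gamma,\qquad K_\gamma(z,z')=\chi_0(z)\chi_0(z')\int e^{iTu(d-n)}a(u,d)\,du,\quad d=d(z,\gamma z').\tag{26}$$
Indeed, the term $Q$ contributes $O(Te^{-An})$, as one sees by moving its contour down. For $G_\Gamma$ we move the contour up to $k=Tu+i$ and use (7) and (9). This gives the amplitude
$$a(u,d)=T^{1/2}w(Tu+i)\,c(s)\,b(s,d)\,e^{-3(d-n)/2},$$
which we may cut off smoothly to $u\in(\frac12,3)$ with negligible error. For $\gamma\notin\mathcal G$ we have $|d-n|\ge\eta$, and integration by parts in $u$ makes the sum of these terms $O(T^{-\infty})$.

For $|d-n|\le5\eta$ the amplitude is bounded in $C^\infty$. Moreover $a(u,n)$ tends to a nonzero multiple of $u^{-1/2}\psi(u)$. Thus $|K_\gamma|\ge c\chi_0(z)\chi_0(z')$ where $|d-n|\le c/T$, and
$$\|K_\gamma\|_2^2\ge c/T\qquad\text{if }|\ell_\gamma-n|\le\eta/4.\tag{27}$$

Work in the disk model with $o=0$. For $\gamma_1,\gamma_2\in\mathcal G$ write $K_i=K_{\gamma_i}$ and $\ell_i=\ell_{\gamma_i}$, and define the Euclidean distances
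$$\theta_{12}=|\gamma_1o-\gamma_2o|,\qquad\theta'_{12}=|\gamma_1^{-1}o-\gamma_2^{-1}o|.$$
Transposition sends $K_\gamma$ to $K_{\gamma^{-1}}$ and exchanges $\theta$ with $\theta'$. Let $I_{12}(z_1,z_2)$ be the kernel of $K_1^*K_2$, and put $p=\gamma_1z_1$ and $q=\gamma_2z_2$. For every $N$, and a sufficiently large constant $C_2$,
$$|I_{12}|\le C_NT^{-1}\langle T\theta_{12}\rangle^{-N}\qquad\text{if }\theta_{12}\ge C_2e^{-n},\tag{28}$$
$$|I_{12}|\le C_NT^{-1}\langle T(\theta_{12}+e^{-n})\rangle^{N}\,\langle T(d(o,p)-d(o,q))\rangle^{-N}.\tag{29}$$

To see (28), note that the integral over $z$ defining $I_{12}$ has phase $T(u'\phi_q-u\phi_p)$. We have $|p-q|=\theta_{12}+O(e^{-n})$, and both points are within $O(e^{-n})$ of the unit circle. So the unit vectors $\nabla\phi_p$ and $\nabla\phi_q$ make an angle comparable to $\theta_{12}$. The gradient of $u'\phi_q-u\phi_p$ is then at least $c(|u-u'|+\theta_{12})$, and by (8) all its derivatives are $O(|u-u'|+\theta_{12})$. Integrate by parts in $z$, and then integrate in $u,u'$.

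For (29), use $|K_\gamma|\le C_N\langle T(d-n)\rangle^{-N}$ and $\phi_p-\phi_q=O(|p-q|)$. The factor $T^{-1}$ is the integral of $\langle T(d(z,p)-n)\rangle^{-2}$ over $z$.

We now compute the second moment. Upper bounds for similar Hilbert–Schmidt norms, up to twice the Ehrenfest time, appear in [8]. Distinct elements of $\mathcal G$ satisfy
$$\max(\theta_{12},\theta_{12}')\ge c_1e^{-n/2}$$
for a small $c_1$. Suppose not, and let $x_i$ be the point of $[o,\gamma_io]$ at distance $n/2$ from $o$. Then $d(x_1,x_2)=O(c_1)$ and $d(\gamma_1^{-1}x_1,\gamma_2^{-1}x_2)\le6\eta+O(c_1)$. So $\gamma_2\gamma_1^{-1}$ moves $x_1$ by less than $\ell_0$, and $\gamma_1=\gamma_2$.

Since $t<2$, (28) or its transpose shows that all off-diagonal terms of $\|H\|_2^2$ are $O(T^{-\infty})$. By (23) and (27),
$$\|H\|_2^2\ge ce^{-(1-\delta)n}\ge cT^{-2+2\delta}.\tag{30}$$
Each derivative of the kernel of $H$ costs a factor $T$, so the singular values with index above $T^{2+\delta}$ contribute $O(T^{-\infty})$ to (30). By (25), the other ones with index above $N_*$ contribute $O(T^{-2+\delta}\log^2T)$. Hence $\sum_{i\le N_*}\sigma_i(H)^2\ge\frac12\|H\|_2^2$, and therefore
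$$N_*\ge\frac{\|H\|_2^2}{2\|H\|^2},\qquad N_*\ge\frac{\|H\|_2^4}{4\|H\|_4^4}.\tag{31}$$
The first inequality, with (24) and (30), gives $N_*\ge cT^{2-(1-\delta)t}/\log^2T$. Apply this to all rational $A>r+18$ and use the monotonicity of $N_V$ in both variables. This proves (2).

For (1) it suffices to take $A=r/2+10$, so that $1<t<2$ and $e^{-n}\le1/T$. We need the fourth moment. A geometric mean of (28) and (29) now gives, without restriction on $\theta_{12}$,
$$|I_{12}(z_1,z_2)|\le C_NT^{-1}\langle T\theta_{12}\rangle^{-N}\big\langle T\big(d(o,\gamma_1z_1)-d(o,\gamma_2z_2)\big)\big\rangle^{-N}.$$
Insert this into $\operatorname{tr}K_1^*K_2K_3^*K_4=\iint I_{12}(z_1,z_2)I_{34}(z_2,z_1)\,dz_1dz_2$. We have $d(o,\gamma z)=\ell_\gamma+\phi_{\gamma^{-1}o}(z)$. So the two differences of distances add up to
$$\ell_*+O(\theta_{14}'+\theta_{23}'),\qquad\ell_*=\ell_1-\ell_2+\ell_3-\ell_4.$$
The integration gains another factor $T^{-1}$, and the trace is bounded by
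$$C_NT^{-3}\big(\langle T\theta_{12}\rangle\langle T\theta_{34}\rangle\langle T\ell_*\rangle\big)^{-N}\big(\langle T\theta_{14}'\rangle\langle T\theta_{23}'\rangle\big)^N.$$
Grouping the factors instead as $(K_2K_3^*)(K_4K_1^*)$ and transposing gives the bound $C_NT^{-3}(\langle T\theta'_{14}\rangle\langle T\theta'_{23}\rangle)^{-3N}$. Taking the geometric mean, we obtain for every $N$
$$|\operatorname{tr}K_1^*K_2K_3^*K_4|\le C_NT^{-3}\big\langle T\max(\theta_{12},\theta_{34},\theta'_{14},\theta'_{23},|\ell_*|)\big\rangle^{-N}.\tag{32}$$

The quadruples that contribute consist of geodesics which exchange partners at a close encounter, as in the work of Sieber and Richter [23]. We claim that for $\Theta\ge1$
$$\#\{(\gamma_1,\dots,\gamma_4)\in\mathcal G^4:\ \theta_{12},\theta_{34},\theta'_{14},\theta'_{23},|\ell_*|\le\Theta/T\}\le C\Theta^Ce^{2\delta n}T^{-\delta}\log T.\tag{33}$$
Since $\#\mathcal G\le CT^2$, we may assume $\Theta\le T^{1/2}$. We use the bound
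$$\#\{\gamma\in\mathcal G:|\gamma o-\zeta|\le\varrho\}\le C(\varrho e^n)^\delta,\qquad\varrho\ge ce^{-n}.\tag{34}$$
To prove it we may take $e^{-n}\le\varrho\le1$ and $\zeta=\gamma_0o$ with $\gamma_0\in\mathcal G$. The points counted lie within distance $n+\log\varrho+C$ of the point of $[o,\zeta]$ at distance $\log(1/\varrho)$ from $o$. That point is within bounded distance of $\Gamma o$, so (5) applies.

Put $\gamma_*=\gamma_1^{-1}\gamma_2$ and $\ell=\ell_{\gamma_*}=d(\gamma_1o,\gamma_2o)$. Let $m=\lfloor\ell/2\rfloor$, and define $m'$ in the same way from $\gamma_3,\gamma_4$. By symmetry we may assume $m\ge m'$. The distance formula in the disk gives $e^m\asymp1+e^n\theta_{12}$, and similarly for $m'$. Hence
$$e^m\le C\Theta e^n/T\le C\Theta T.\tag{35}$$
By (34) there are $O(e^{\delta(n+m')})$ pairs $(\gamma_3,\gamma_4)$ with a given $m'$. Fix such a pair and fix $m$. We show that there are $O(\Theta^8)$ choices of $\gamma_*$, and for each of them $O((\Theta e^{n-m}/T)^\delta)$ choices of $\gamma_1$. For bounded $m$ this follows from $\theta'_{14}\le\Theta/T$ and (34), so assume that $m$ is large.

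Let $\vartheta$ be the angle at $o$ between $\gamma_1^{-1}o$ and $\gamma_*o$. These two points are at distance $\ell_2$ from each other. The law of cosines reads
$$\cosh\ell_2=\cosh(\ell_1-\ell)+2\sinh\ell_1\sinh\ell\,\sin^2(\vartheta/2).$$
Multiplying by $2e^{-\ell_1}$ and using (35) and $|\ell_*|\le\Theta/T$, we find
$$2\sinh\ell\,\sin^2(\vartheta/2)=e^{\ell_3-\ell_4}-e^{-\ell}+O(\Theta/T).\tag{36}$$
The right side is comparable to $1$, so $\vartheta\asymp e^{-m}$. Once $\gamma_*$ is given, (36) determines $\vartheta$ up to $O(\Theta e^{-m}/T)$. By (35), $\gamma_1^{-1}o$ is then confined to two Euclidean disks of radius $O(\Theta e^{-m}/T)$. Now (34) gives the stated number of choices of $\gamma_1$.

To count $\gamma_*$, note that the direction of $\gamma_*o$ is within $C(e^{-m}+\Theta/T)\le C\Theta^2e^{-m}$ of that of $\gamma_4^{-1}o$. Exchanging $\gamma_1$ and $\gamma_2$ shows the same for $\gamma_*^{-1}o$ and $\gamma_3^{-1}o$. For $i=3,4$, let $x_i$ be the point at distance $m$ from $o$ in the direction of $\gamma_i^{-1}o$. The midpoint of $[o,\gamma_*o]$ is then within $4\log\Theta+C$ of both $x_4$ and $\gamma_*x_3$. The orbit of $x_3$ is $\ell_0$-separated, so comparison of areas leaves $O(\Theta^8)$ choices of $\gamma_*$.

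The number in (33) is therefore at most
$$C\Theta^9\sum_{m'\le n+C}e^{\delta(n+m')}\sum_{m\ge m'}e^{\delta(n-m)}T^{-\delta}\le C\Theta^9\,n\,e^{2\delta n}T^{-\delta},$$
which proves the claim. Summing (32) over dyadic values of $\Theta$ gives
$$\|H\|_4^4\le Ce^{-2(1-\delta)n}\,T^{-1-\delta}\log T.$$
With (30) and the second inequality in (31), this yields $N_V(A,4T)\ge cT^{1+\delta}/\log T$ for all large dyadic $T$. Monotonicity gives (1), and the theorem is proved.

The theorem has limits that should be stated. It gives no new lower bound for $V=0$, for smooth potentials in a fixed strip, or for the hard disks of [1]. The resonances it counts may be created by the potential. The strips are much wider than $(1-\delta)/2$, half the classical escape rate, near which the computations of [1] place the peak of the density. The factor $\log T$ in (1) comes from the sum over $m'$, that is, over the position of the encounter, and we do not know how to remove it.

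In conclusion, on every non-elementary convex co-compact hyperbolic surface of infinite area the exponent $1+\delta$ is attained by fixed self-adjoint operators which differ from the Laplacian by an arbitrarily small $C^r$ potential outside the convex core. Throughout the interval of widths in (4) the exponent depends only on the dimension of the repeller. Once the width exceeds the regularity of the potential by a fixed amount, the fractal law almost surely fails.

&nbsp;

[1] W. T. Lu, S. Sridhar and M. Zworski, Phys. Rev. Lett. **91**, 154101 (2003).

[2] D. Borthwick, *Spectral Theory of Infinite-Area Hyperbolic Surfaces*, 2nd ed., Birkhäuser, 2016.

[3] B. R. Hunt, T. Sauer and J. A. Yorke, Bull. Amer. Math. Soc. **27**, 217 (1992).

[4] J. Sjöstrand, Duke Math. J. **60**, 1 (1990).

[5] L. Guillopé, K. K. Lin and M. Zworski, Commun. Math. Phys. **245**, 149 (2004); see also M. Zworski, Invent. Math. **136**, 353 (1999).

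[6] J. Sjöstrand and M. Zworski, Duke Math. J. **137**, 381 (2007); K. Datchev and S. Dyatlov, Geom. Funct. Anal. **23**, 1145 (2013); S. Nonnenmacher, J. Sjöstrand and M. Zworski, Ann. of Math. **179**, 179 (2014).

[7] F. Naud, Invent. Math. **195**, 723 (2014); L. Vacossin, arXiv:2301.11077; T. Cunningham, arXiv:2602.20392; L. Soares, arXiv:2301.03023 and arXiv:2610.17276.

[8] S. Dyatlov, J. Eur. Math. Soc. **21**, 1595 (2019); S. Dyatlov and J. Galkowski, arXiv:1703.06515.

[9] L. Guillopé and M. Zworski, Geom. Funct. Anal. **9**, 1156 (1999).

[10] V. Petkov, Asymptot. Anal. **30**, 81 (2002); E. Schenck, arXiv:1806.06745.

[11] D. Jakobson and F. Naud, Anal. PDE **3**, 207 (2010).

[12] S. Nonnenmacher and M. Zworski, Commun. Math. Phys. **269**, 311 (2007).

[13] D. Borthwick, T. J. Christiansen, P. D. Hislop and P. A. Perry, arXiv:1005.5400.

[14] M. Hager and J. Sjöstrand, Math. Ann. **342**, 177 (2008); J. Sjöstrand, arXiv:0802.3584 and arXiv:1111.3549; W. Bordeaux Montrieux and J. Sjöstrand, Ann. Fac. Sci. Toulouse Math. **19**, 567 (2010).

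[15] M. Zworski, J. Funct. Anal. **73**, 277 (1987); O. Gannot and J. Wunsch, arXiv:1809.03012.

[16] H. Schomerus and J. Tworzydło, Phys. Rev. Lett. **93**, 154102 (2004).

[17] D. Sullivan, Publ. Math. IHÉS **50**, 171 (1979).

[18] R. Bruggeman, J. Lewis and D. Zagier, *Function theory related to the group* $\mathrm{PSL}_2(\mathbb R)$, in Dev. Math. **28**, Springer, 2013.

[19] S. Dyatlov and M. Zworski, *Mathematical Theory of Scattering Resonances*, Amer. Math. Soc., 2019.

[20] I. C. Gohberg and M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Amer. Math. Soc., 1969, Ch. V, §5.

[21] S. Dyatlov and A. Waters, Appl. Math. Res. Express **2016**, 68.

[22] S.-H. Tang and M. Zworski, Math. Res. Lett. **5**, 261 (1998).

[23] M. Sieber and K. Richter, Phys. Scr. **T90**, 128 (2001).
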